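\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Superlogarithmic Fourier decay of Bernoulli convolutions
and fractional parts of powers of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\theta>1$ be an algebraic number and let $\mu$ be the law of
$\sum_{n\geq0}\theta^{-n}U_n$, where the $U_n$ are independent and have
a common distribution with at least two atoms. We prove that
$|\widehat\mu(z)|\leq\exp\{-c(\log\log|z|)^2\}$ for large $|z|$, unless
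$\theta$ is a Pisot or a Salem number. For rational $\theta$ such as
$3/2$, the bound available since Kershner's work of 1936 has been a fixed
negative power of $\log|z|$. It follows that the characteristic function
of a biased Bernoulli convolution with algebraic $\theta$ decays faster
than every power of $\log|z|$ if and only if $\theta$ is neither Pisot
nor Salem. The underlying arithmetic result is that, for such $\theta$
and uniformly in $\xi\in[1,\theta]$, at least $c(\log N)^2$ of the
numbers $\xi,\xi\theta,\ldots,\xi\theta^N$ stay a fixed distance away
from the integers.
\end{abstract}

\section{Introduction}\label{sec1}

Let $\theta>1$ and let $U_0,U_1,\ldots$ be independent random variables
with a common distribution $\rho$ satisfying
$\int\log^+|x|\,\rho(dx)<\infty$. The law $\mu=\mu_{\theta,\rho}$ of
$\sum_{n=0}^\infty\theta^{-n}U_n$ has characteristic function
\begin{equation}\label{eq-product}
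\widehat\mu(z)=\prod_{n=0}^\infty\widehat\rho(\theta^{-n}z),
\qquad z\in\mathbb R.
\end{equation}
When $\rho$ has finite support, $\mu$ is a homogeneous self-similar
measure. When $\rho$ is carried by two points, $\mu$ is a
\textit{Bernoulli convolution}, which is called \textit{biased} if the
two masses are different. See Peres, Schlag and Solomyak \cite{PSS} for
a survey.

The behavior of $\widehat\mu$ at infinity depends on the arithmetic of
$\theta$. An algebraic integer $\theta>1$ whose other conjugates lie in
the closed unit disc is a \textit{Pisot number} if none of them is on the
unit circle, and a \textit{Salem number} otherwise. For unbiased
Bernoulli convolutions with $\theta\neq2$, Erd\H{o}s \cite{Er39} and
Salem \cite{Sa} showed that $\widehat\mu(z)\to0$ exactly when $\theta$ is
not Pisot. By Erd\H{o}s \cite{Er40} and Kahane \cite{Ka},
$|\widehat\mu(z)|$ is bounded by a negative power of $|z|$ for all
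$\theta$ outside a set of Hausdorff dimension zero. For individual
parameters such a bound is known only in special families, for instance
for Garsia numbers (Dai, Feng and Wang \cite{DFW}). For rational
$\theta\notin\Z$, Kershner \cite{Ke} proved in 1936 that
\begin{equation}\label{eq-log}
\widehat\mu(z)=O\bigl((\log|z|)^{-A}\bigr)\qquad\mbox{for some }A>0.
\end{equation}
The rational case was revisited by Dai \cite{Da}. Bufetov and Solomyak
\cite{BS} obtained (\ref{eq-log}) for algebraic integers that are neither
Pisot nor Salem, and Gao and Ma \cite{GM} and Varj\'u and Yu \cite{VY}
extended it to more general self-similar measures. As far as we know, no
bound of smaller order than (\ref{eq-log}) has appeared for this class of
parameters, even for $\theta=3/2$. The size of $A$ matters in
applications. For example, the counting theorem of Pollington, Velani,
Zafeiropoulos and Zorin \cite{PVZZ} for lacunary sequences requires
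$A>2$.

Two problems are thus left open. One is whether a power of the logarithm
can be the true rate for any of these parameters. The other is to
determine the algebraic $\theta$ for which (\ref{eq-log}) holds with
every $A$. We show that, if $\theta$ is algebraic and neither Pisot nor
Salem, and if $\rho$ has at least two atoms, then
\begin{equation}\label{eq-main}
|\widehat\mu(z)|\leq\exp\{-c(\log\log|z|)^2\}
=(\log|z|)^{-c\log\log|z|}
\end{equation}
for some $c>0$ and all large $|z|$. This settles the first problem in the
negative. For Pisot and Salem numbers, a classical construction shows
that biased Bernoulli convolutions violate (\ref{eq-log}) when $A$ is
large, so that the second problem is settled for these laws. We do not
obtain decay like a power of $|z|$, which remains open for $\theta=3/2$,
and our proof does not give a numerical value of $c$.

Because of (\ref{eq-product}), an upper bound for $\widehat\mu$ follows
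from a lower bound for the number of $n\leq N$ for which $\xi\theta^n$ is
not close to an integer, provided that this bound is uniform in the real
number $\xi\in[1,\theta]$. The study of these fractional parts goes back
to Pisot \cite{Pi} and Vijayaraghavan \cite{Vi}; see also Flatto,
Lagarias and Pollington \cite{FLP} and Dubickas \cite{Du}. An argument
of Liouville type produces one such $n$ in every interval $[M,CM]$, hence
$c\log N$ of them in all, and this is what lies behind (\ref{eq-log}).
For $\xi=1$ and rational $\theta$, a theorem of Mahler \cite{Ma57}
implies that the count divided by $\log N$ tends to infinity. We prove
the uniform lower bound $c(\log N)^2$.

Section~\ref{sec2} contains the arithmetic part of the work. We consider
a power series with bounded integer coefficients at an algebraic point
where it converges for two absolute values. If the sum is zero for one of
them and nonzero for the other, then at least $c(\log N)^2$ of the first
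$N$ coefficients are nonzero. The closest results known to us come from
the Subspace Theorem: Corvaja and Zannier \cite{CZ} treated series with
Hadamard gaps at arbitrary algebraic points, and Bugeaud and Evertse
\cite{BE} found about $(\log N)^{3/2}$ digit changes in the expansion of
an algebraic irrational in an integer base. Our proof does not use the
Subspace Theorem. If the series is too sparse, then on many scales its
exponents lie near an arithmetic progression. On each such scale an
auxiliary polynomial, in the manner of Mahler's method \cite{Ma29}, shows
that the partial sum has bounded degree over a certain field. Comparison
of the two absolute values then singles out a difference of two
conjugates, whose degree is bounded and yet must increase strictly from
each scale to the next. The comparison of branches at different places is
an idea from Runge's method (see Bombieri \cite{Bo}). The use of
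ultrapowers, in which fields of numbers behave like fields of functions,
is due to Robinson and Roquette \cite{RR}.

In Section~\ref{sec3} we deduce the results on fractional parts and on
$\widehat\mu$, and give examples.

We write $\|x\|$ for the distance from a real number $x$ to the nearest
integer, and $\#S$ for the number of elements of a set $S$. For heights,
Liouville's inequality and Siegel's lemma we refer to Bombieri and Gubler
\cite{BG}.

\section{Nonzero coefficients of power series with an algebraic zero}
\label{sec2}

By an \textit{absolute value} $u$ we mean an absolute value $|\cdot|_u$
on $\overline\Q$ that extends the ordinary or a $p$-adic absolute value
of $\Q$. The completion of $\overline\Q$ is denoted by $\C_u$. Let $h$ be
the absolute logarithmic Weil height. We have $h(1/x)=h(x)$,
$h(xy)\leq h(x)+h(y)$ and $h(x+y)\leq h(x)+h(y)+\log2$. A root of a monic
polynomial has height at most $\log2$ plus the sum of the heights of the
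coefficients. If $0\neq Q\in\Z[X]$ and $L(Q)$ is the sum of the moduli of
its coefficients, then
\begin{equation}\label{eq-height}
h(Q(x))\leq\log L(Q)+(\deg Q)\,h(x).
\end{equation}
Liouville's inequality states that
\begin{equation}\label{eq-liouville}
\bigl|\log|x|_u\bigr|\leq[\Q(x):\Q]\,h(x),\qquad x\neq0.
\end{equation}
We use Siegel's lemma in the following form: a homogeneous linear system
in $M$ unknowns, with at most $M/2$ equations and integer coefficients
bounded by $H\geq1$, has a nonzero integer solution bounded by $MH$.

\begin{theorem}\label{thm-series}
Let $\beta\neq0$ be algebraic, let $v$ and $w$ be absolute values with
$|\beta|_v<1$ and $|\beta|_w<1$, and let $B\geq1$. There are $c>0$ and
$N_0$, depending only on $\beta$, $v$, $w$ and $B$, with the following
property. If $d_0,d_1,\ldots$ are integers such that $|d_m|\leq B$,
\begin{equation}\label{eq-hyp}
\sum_{m=0}^\infty d_m\beta^m=0\ \mbox{ in }\C_v
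\qquad\mbox{and}\qquad
\biggl|\sum_{m=0}^\infty d_m\beta^m\biggr|_w\geq\frac1B
\ \mbox{ in }\C_w,
\end{equation}
then $\#\{m\leq N: d_m\neq0\}\geq c(\log N)^2$ for all $N\geq N_0$.
\end{theorem}

We prepare four lemmas. The first one finds nested arithmetic
progressions near a sparse set, and the second one is purely algebraic.

\begin{lemma}\label{lem-scales}
Fix $r\geq1$ and let $k$ be a sufficiently large integer. Suppose that
$N\geq e^k$, $S\subset\{0,\ldots,N\}$ and $\#S\leq(\log N)^2/k$. Then
there are integers
\[
N/k\geq n_1\geq g_1\geq n_2\geq\cdots\geq n_r\geq g_r\geq n_{r+1}
\geq N^{2/3}
\]
such that, for $1\leq j\leq r$, we have $g_j\geq kn_{j+1}/2$ and every
$m\in S\cap(n_j,kn_j]$ can be written as
\begin{equation}\label{eq-expansion}
m=m_jg_j+m_{j+1}g_{j+1}+\cdots+m_rg_r+m_{r+1}
\end{equation}
with integers satisfying $m_j\geq0$, $|m_i|\leq3n_i/g_i$ for
$j<i\leq r$, and $|m_{r+1}|\leq2n_{r+1}$.
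\end{lemma}

\begin{proof}
Put $\ell=\log N$, $\eta=1/(6r+6)$ and
\[
J_j=[N^{1-2j\eta},N^{1-(2j-1)\eta}],\qquad 1\leq j\leq r+1.
\]
These intervals lie in $[N^{2/3},N^{1-\eta}]$, and consecutive ones are
separated by the factor $N^\eta\geq2k$. Call a power $n$ of $4$
\textit{sparse} if $\#(S\cap(n,kn])\leq\ell/\sqrt k$. An element of $S$
belongs to $(n,kn]$ for at most $1+\log_4k$ powers $n$ of $4$. Hence at
most $(1+\log_4k)\ell/\sqrt k$ powers fail to be sparse. Each $J_j$
contains at least $\eta\ell/\log4-1$ powers of $4$, and therefore at
least $\eta\ell/2$ sparse ones when $k$ is large.

Choose a sparse $n_1\in J_1$ and let $T_1=S\cap(n_1,kn_1]$. Suppose that
$j\leq r$ and that we have chosen $n_j\in J_j$ and a set $T_j$ of at most
$j\ell/\sqrt k$ integers in $[-N,N]$. For each set $I$ of sparse powers
in $J_{j+1}$ let $\tau_I=\sum_{n\in I}(kn)^{-1}$. The number of sets $I$
is at least $2^{\eta\ell/2}$, which exceeds $k^{r\ell/\sqrt k}$ for large
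$k$. By the pigeonhole principle there are $I\neq I'$ such that
$\tau=|\tau_I-\tau_{I'}|$ satisfies
\[
\|\tau m\|\leq1/k,\qquad m\in T_j.
\]
Let $n_{j+1}$ be the smallest element of the symmetric difference of $I$
and $I'$. Since $\sum_{i\geq1}4^{-i}=1/3$, we have
$2/3\leq kn_{j+1}\tau\leq4/3$. Thus $g_j=\lfloor1/\tau\rfloor$ satisfies
$kn_{j+1}/2\leq g_j\leq2kn_{j+1}\leq n_j$. For $m\in T_j$ let $m_j$ be an
integer nearest to $\tau m$. Then
\[
|m-m_jg_j|\leq\frac1{k\tau}+|m_j|
\leq\frac32n_{j+1}+2N^{1/3}+1\leq2n_{j+1}.
\]
Let $T_{j+1}$ consist of these remainders $m-m_jg_j$ and of
$S\cap(n_{j+1},kn_{j+1}]$. It has at most $(j+1)\ell/\sqrt k$ elements,
so the construction can be continued.

Starting from $m\in S\cap(n_j,kn_j]$ and taking remainders successively,
we obtain (\ref{eq-expansion}) with $m_j\geq0$. For $j<i\leq r$, the
number $m_ig_i$ is the difference of two remainders, and so its modulus
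is at most $2n_i+2n_{i+1}\leq3n_i$.
\end{proof}

\begin{lemma}\label{lem-degree}
Let $F$ be a field of characteristic zero and let $x\neq x'$ be
conjugate over $F$. Then the degree of $x-x'$ over $F(x')$ is strictly
smaller than its degree over $F$.
\end{lemma}

\begin{proof}
Let $G$ and $\Gamma$ be the minimal polynomials over $F$ of $x$ and of
$x-x'$, respectively. The roots $\delta_1,\ldots,\delta_d$ of $\Gamma$
are nonzero. Their sum is zero, because $x$ and $x'$ have the same trace
from the splitting field of $G$ to $F$. Suppose that $\Gamma$ remains
irreducible over $F(x')$. Then it divides $G(x'+X)$, with which it shares
the root $x-x'$. Hence $x'$ is the arithmetic mean of the roots
$x'+\delta_1,\ldots,x'+\delta_d$ of $G$, all different from $x'$. This
is impossible, by a remark that goes back to Smyth \cite{Sm}. Indeed, by
conjugation every root of $G$ would be a mean of other roots, which
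fails for the largest root in a lexicographic order on the
$\Q$-vector space spanned by the roots.
\end{proof}

For the remaining two lemmas we assume that Theorem~\ref{thm-series} is
false for some $\beta$, $v$, $w$ and $B$. Let $K=\Q(\beta)$ and
$s=[K:\Q]$. Fix a positive integer $C$ with
\begin{equation}\label{eq-C}
C\log(1/|\beta|_v)>2s\,h(\beta),
\end{equation}
and put
\[
E=4sC,\qquad r=E^2+1.
\]
For every large $k$ there are a sequence $(d_m)$ satisfying the
hypotheses of the theorem and an integer $N\geq e^k$ such that
$S=\{m\leq N:d_m\neq0\}$ has at most $(\log N)^2/k$ elements.
Lemma~\ref{lem-scales} provides $n_j$ and $g_j$. The dependence of all
these objects on $k$ is suppressed in the notation.

Fix a nonprincipal ultrafilter on the set of indices $k$. From now on, a
number or polynomial that depends on $k$ is regarded as an element of the
corresponding ultrapower. That is, equalities and inequalities are
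required only on a set of indices belonging to the ultrafilter, and
limits and the symbols $O$ and $o$ are taken along it. Thus
\begin{equation}\label{eq-orders}
n_{j+1}=o(g_j),\qquad g_j\leq n_j,\qquad \log N=o(n_{r+1}).
\end{equation}
Algebraic notions concerning subfields of an ultrapower have their usual
meaning. In particular, minimal polynomials have a finite degree not
depending on $k$.

For $u\in\{v,w\}$ and $1\leq j\leq r+1$, define subsets of the
ultrapower of $\C_u$ by
\[
\cO_j^u=\{x:\log^+|x|_u=O(n_j)\},\qquad
\fm_j^u=\{x:|x|_u\leq e^{-An_j}\mbox{ for every constant }A\}.
\]
Then $\cO_j^u$ is a ring and $\fm_j^u$ is an ideal in it. Every element
of $\cO_j^u\setminus\fm_j^u$ is a unit, so this ideal is maximal. Note
that $\fm_j^u\subset\fm_{j+1}^u$. Let $\Omega_j$ be the set of elements
of the ultrapower of $\overline\Q$ that have degree $O(1)$ over $\Q$ and
height $O(n_j)$. By the properties of $h$ recalled above, $\Omega_j$ is
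an algebraically closed field. By (\ref{eq-liouville}),
\begin{equation}\label{eq-units}
\Omega_j\subset\cO_j^u,\qquad \Omega_j\cap\fm_j^u=\{0\}.
\end{equation}

Next we define smaller fields. Given a Laurent polynomial $P$ over $K$
in any number of variables, expand its coefficients in the basis
$1,\beta,\ldots,\beta^{s-1}$. Write all the resulting rational
coordinates as $b_\alpha/q$ with least common denominator $q$, and set
$\sigma(P)=\log(q+\sum_\alpha|b_\alpha|)$. Both $\sigma(P+P')$ and
$\sigma(PP')$ are at most $\sigma(P)+\sigma(P')+O(1)$. Let $\deg_iP$
denote the largest modulus of an exponent of $X_i$ in $P$. For
$1\leq j\leq r+1$, let $\cP_j$ be the ring of those
$P\in K[X_j^{\pm1},\ldots,X_r^{\pm1}]$, depending on $k$, for which
\[
\sigma(P)=O(n_{r+1}),\qquad \deg_iP=O(n_i/g_i)\quad(j\leq i\leq r).
\]
The elements of $\cP_{r+1}$ involve no variables. For $j\leq r$, let
$\cP_j^+$ be the larger ring obtained by dropping the condition on
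$\deg_jP$. Write $P[\beta]$ for the value of $P$ at $X_i=\beta^{g_i}$.
Let $F_j$ and $F_j^+$ be the fields generated by these values for
$P\in\cP_j$ and $P\in\cP_j^+$, respectively. Clearing denominators and
using (\ref{eq-height}), we see that
\[
F_j\subset\Omega_j.
\]

\begin{lemma}\label{lem-lowest}
Let $1\leq j\leq r$.

\textup{(a)} If $0\neq P\in\cP_j^+$ and $m$ is the lowest exponent of
$X_j$ in $P$, then
\begin{equation}\label{eq-lowest}
P[\beta]=\beta^{mg_j}a(1+y),\qquad 0\neq a\in F_{j+1},\quad
y\in\fm_{j+1}^v\cap\fm_{j+1}^w.
\end{equation}
In particular, $P[\beta]\neq0$.

\textup{(b)} Every element of $F_j^+\cap\fm_j^v$ belongs to $\fm_j^w$.

\textup{(c)} Every element of $F_j^+\cap\cO_{j+1}^w$ is congruent modulo
$\fm_{j+1}^w$ to an element of $F_{j+1}$.
\end{lemma}

\begin{proof}
(a) We use downward induction on $j$. Write $P=X_j^m(P_0+X_jP_1)$, where
$0\neq P_0\in\cP_{j+1}$ and $P_1$ contains no negative power of $X_j$.
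The number $a=P_0[\beta]\in F_{j+1}$ is nonzero. This is trivial for
$j=r$ and is the induction hypothesis for $j<r$. Let $u\in\{v,w\}$. By
(\ref{eq-units}), $\log|a|_u=O(n_{j+1})$. Since $|\beta^{g_j}|_u<1$, the
bounds on $\sigma(P)$ and on $\deg_iP$ for $i>j$ give
$\log^+|P_1[\beta]|_u=O(n_{j+1})$. Hence $y=\beta^{g_j}P_1[\beta]/a$
satisfies
\[
\log|y|_u\leq-g_j\log(1/|\beta|_u)+O(n_{j+1}),
\]
and $y\in\fm_{j+1}^u$ by (\ref{eq-orders}).

(b) Taking quotients, we see that every nonzero $x\in F_j^+$ has the
form displayed in (\ref{eq-lowest}), with an integer $m$ depending on
$k$. Consequently
\begin{equation}\label{eq-size}
\log|x|_u=-mg_j\log(1/|\beta|_u)+O(n_{j+1}),\qquad u\in\{v,w\}.
\end{equation}
So $x\in\fm_j^u$ if and only if $mg_j/n_j\to+\infty$, and this condition
does not involve $u$.

(c) If $0\neq x\in\cO_{j+1}^w$, then $m\geq0$ by (\ref{eq-size}) and
(\ref{eq-orders}). If $m\geq1$, then $x\in\fm_{j+1}^w$. If $m=0$, then
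$x-a=ay\in\fm_{j+1}^w$.
\end{proof}

For $1\leq j\leq r$ put
\[
x_j=\sum_{m\leq n_j}d_m\beta^m,\qquad
t_j=\sum_{n_j<m\leq kn_j}d_m\beta^m,
\]
and let $\omega$ be the sum of the whole series in $\C_w$. All of these
are bounded for the relevant absolute values. Since $k\to\infty$,
(\ref{eq-hyp}) yields
\begin{equation}\label{eq-congruences}
x_j+t_j\in\fm_j^v,\qquad x_j+t_j-\omega\in\fm_j^w,\qquad
\omega\notin\fm_j^w.
\end{equation}
Using (\ref{eq-expansion}), define
\[
\varphi_j=\sum_{m\in S\cap(n_j,kn_j]}
d_m\beta^{m_{r+1}}X_j^{m_j}\cdots X_r^{m_r}.
\]
The coordinates of the numbers $\beta^{m_{r+1}}$ have a common
denominator and numerators bounded by $e^{O(n_{r+1})}$, and there are at
most $N$ terms. Hence $\varphi_j\in\cP_j^+$ and
$t_j=\varphi_j[\beta]\in F_j^+$.

\begin{lemma}\label{lem-algebraic}
For $1\leq j\leq r$, the element $x_j$ is algebraic over $F_j$, of degree
at most $E$.
\end{lemma}

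\begin{proof}
Let $D=\lceil En_j/g_j\rceil$, so that $En_j\leq Dg_j=O(n_j)$. For
$j<i\leq r$ let $D_i=\lceil12Ern_i/g_i\rceil$, and let $D'$ be the
product of the $D_i$, with $D'=1$ if $j=r$. We look for
$A_0,\ldots,A_E\in\Z[X_j,\ldots,X_r]$, of degree less than $D$ in $X_j$
and less than $D_i$ in $X_i$, such that
\[
R=\sum_{l=0}^EA_l(-\varphi_j)^l
\]
contains only powers $X_j^m$ with $m\geq CD$.

No negative power of $X_j$ occurs in $R$. For $i>j$, the exponent of
$X_i$ ranges over at most $D_i+6En_i/g_i\leq(1+1/(2r))D_i$ values. Since
$(1+1/(2r))^r<2$, our requirement consists of at most $2CDD'$ linear
equations over $K$, and hence of at most $2sCDD'$ equations over $\Q$.
After clearing denominators, their coefficients are integers bounded by
$e^{O(n_{r+1})}$. The number of unknowns is $(E+1)DD'$. This is more than
twice the number of equations and is at most $N^{O(1)}$. By Siegel's
lemma there is a nonzero solution with $\sigma(A_l)=O(n_{r+1})$ for all
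$l$. Thus $A_l\in\cP_j$, and by Lemma~\ref{lem-lowest}(a) the elements
$A_l[\beta]$ of $F_j$ are not all zero. It remains to show that
\[
\Lambda=\sum_{l=0}^EA_l[\beta]\,x_j^l
\]
vanishes.

Suppose that $\Lambda\neq0$. We can write $\Lambda=Q(\beta)$, where
$Q\in\Z[X]$ has degree at most $Dg_j+En_j+O(n_{j+1})$ and
$\log L(Q)=O(n_{r+1})$. By (\ref{eq-height}) and (\ref{eq-liouville}),
\begin{equation}\label{eq-lower}
\log|\Lambda|_v\geq-2s\,h(\beta)Dg_j-O(n_{j+1}).
\end{equation}
On the other hand, $x_j\equiv-t_j$ modulo $\fm_j^v$, and so
$\Lambda-R[\beta]\in\fm_j^v$. If $R\neq0$, we estimate $R[\beta]$ by
Lemma~\ref{lem-lowest}(a). In either case, as $Dg_j=O(n_j)$, we get
\begin{equation}\label{eq-upper}
\log|\Lambda|_v\leq-C\log(1/|\beta|_v)Dg_j+O(n_{j+1}).
\end{equation}
Since $n_{j+1}=o(Dg_j)$, the estimates (\ref{eq-lower}) and
(\ref{eq-upper}) contradict (\ref{eq-C}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-series}]
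We derive a contradiction in the setting above. Let $1\leq j\leq r$ and
let $G_j$ be the monic minimal polynomial of $x_j$ over $F_j$. Its
coefficients and its roots lie in $\Omega_j$. By (\ref{eq-units}) and
(\ref{eq-congruences}) we have $G_j(-t_j)\in\fm_j^v$. Since
$G_j(-t_j)\in F_j^+$, Lemma~\ref{lem-lowest}(b) shows that
$G_j(-t_j)\in\fm_j^w$. This ideal is prime, so $G_j$ has a root $x_j'$
with
\begin{equation}\label{eq-branch}
x_j'+t_j\in\fm_j^w.
\end{equation}
Put $\gamma_j=x_j-x_j'\in\Omega_j$. Then (\ref{eq-congruences}) gives
\begin{equation}\label{eq-gamma}
\gamma_j-\omega\in\fm_j^w,
\end{equation}
and in particular $\gamma_j\neq0$. Let $\kappa_j$ be the degree of
$\gamma_j$ over $F_j$. By Lemma~\ref{lem-algebraic},
$1\leq\kappa_j\leq E^2$. As $r=E^2+1$, it suffices to prove that
\begin{equation}\label{eq-descent}
\kappa_{j+1}<\kappa_j,\qquad 1\leq j<r.
\end{equation}

By Lemma~\ref{lem-degree} there is a relation
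\[
\sum_{i=0}^{\kappa_j-1}b_i\gamma_j^i=0
\]
with $b_i\in F_j(x_j')$ not all zero. Dividing by a coefficient of largest
absolute value, we may assume that $|b_i|_w\leq1$ for all $i$ and that
one $b_i$ equals $1$. Each $b_i$ is a polynomial in $x_j'$ with
coefficients in $F_j$. By (\ref{eq-branch}) it is therefore congruent
modulo $\fm_j^w$, and hence modulo $\fm_{j+1}^w$, to an element of
$F_j^+$. That element lies in $\cO_{j+1}^w$. By
Lemma~\ref{lem-lowest}(c) there are $b_i'\in F_{j+1}$ with
$b_i-b_i'\in\fm_{j+1}^w$. They are not all zero, since
$1\notin\fm_{j+1}^w$.

By (\ref{eq-gamma}), both $\gamma_j$ and $\gamma_{j+1}$ lie in
$\cO_{j+1}^w$ and are congruent to $\omega$ modulo $\fm_{j+1}^w$. It
follows that
\[
\sum_{i=0}^{\kappa_j-1}b_i'\gamma_{j+1}^i
\in\Omega_{j+1}\cap\fm_{j+1}^w.
\]
By (\ref{eq-units}) this sum is zero. This proves (\ref{eq-descent}) and
completes the proof.
\end{proof}

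\begin{example}
The condition at $w$ in (\ref{eq-hyp}) cannot be omitted. If
$P\in\Z[X]$ is the minimal polynomial of $\beta$, then
$P(X)\sum_{i\geq1}X^{i!}$ has bounded coefficients and vanishes at
$\beta$ for every absolute value $u$ with $|\beta|_u<1$. But only
$o(\log N)$ of its first $N$ coefficients are nonzero.
\end{example}

\section{Fractional parts and decay of characteristic functions}
\label{sec3}

In this section $\theta>1$ is a real algebraic number of degree $s$. Let
$L(\theta)$ be the sum of the moduli of the coefficients of its primitive
minimal polynomial over $\Z$. If $\theta=p/q$ in lowest terms, then
$L(\theta)=p+q$.

\begin{theorem}\label{thm-fractional}
Suppose that $\theta$ is neither a Pisot nor a Salem number. There are
$c=c(\theta)>0$ and $N_0=N_0(\theta)$ such that
\begin{equation}\label{eq-count}
\#\{0\leq n\leq N:\|\xi\theta^n\|\geq1/L(\theta)\}\geq c(\log N)^2
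\end{equation}
for all $N\geq N_0$ and all real $\xi\in[1,\theta]$.
\end{theorem}

By a shift of the index, (\ref{eq-count}) holds for every real
$\xi\neq0$ if $c$ is replaced by $c/2$ and $N_0$ is allowed to depend on
$\xi$.

\begin{proof}[Proof of Theorem~\ref{thm-fractional}]
Let $\beta=1/\theta$ and let $P(X)=\sum_{i=0}^sp_iX^i$ be its primitive
minimal polynomial, so that $L(P)=L(\theta)$. Write
$\xi\theta^n=a_n+\varepsilon_n$ with $a_n\in\Z$ and
$|\varepsilon_n|=\|\xi\theta^n\|$. Following Pisot \cite{Pi}, consider
the series
\begin{equation}\label{eq-f1}
f(X)=\sum_{m=0}^\infty d_mX^m=P(X)\sum_{n=0}^\infty a_nX^n,
\end{equation}
which has integer coefficients. It can also be written as
\begin{equation}\label{eq-f2}
f(X)=\xi\,\frac{P(X)}{1-\theta X}-P(X)\sum_{n=0}^\infty\varepsilon_nX^n.
\end{equation}
The first term on the right is a polynomial of degree $s-1$. Hence the
$d_m$ are bounded by a constant depending only on $\theta$, and
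\begin{equation}\label{eq-digits}
d_m=-\sum_{i=0}^sp_i\varepsilon_{m-i},\qquad m\geq s.
\end{equation}

Let $w$ be the ordinary absolute value on $\overline\Q\subset\C$. From
(\ref{eq-f2}) we obtain $f(\beta)=-\xi\beta P'(\beta)$ in $\C_w$, and
therefore $|f(\beta)|_w\geq\beta|P'(\beta)|>0$. To choose $v$, we
distinguish two cases.

\textit{Case} 1: $\theta$ is not an algebraic integer. Then there is a
nonarchimedean absolute value $v$ with $|\theta|_v>1$. The series
$\sum a_n\beta^n$ converges in $\C_v$, and (\ref{eq-f1}) gives
$f(\beta)=0$ in $\C_v$.

\textit{Case} 2: $\theta$ is an algebraic integer. By assumption it has a
conjugate $\theta'\neq\theta$ with $|\theta'|>1$. Both terms in
(\ref{eq-f2}) vanish at $X=1/\theta'$. Thus $f(\beta)=0$ in $\C_v$, where
$v$ is induced by an embedding of $\overline\Q$ into $\C$ that sends
$\theta$ to $\theta'$.

In both cases Theorem~\ref{thm-series} applies, with $v$, $w$ and $B$
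depending only on $\theta$. So at least $c(\log N)^2-s$ of the integers
$d_s,\ldots,d_N$ are nonzero when $N$ is large. For each such $d_m$,
(\ref{eq-digits}) shows that $|\varepsilon_n|\geq1/L(\theta)$ for some
$n\in[m-s,m]$. A given $n$ arises from at most $s+1$ values of $m$. This
proves (\ref{eq-count}), with a smaller constant $c$.
\end{proof}

We now return to the law $\mu_{\theta,\rho}$ of (\ref{eq-product}).

\begin{theorem}\label{thm-decay}
Let $\theta>1$ be algebraic and write $\mu=\mu_{\theta,\rho}$.

\textup{(a)} Suppose that $\theta$ is neither a Pisot nor a Salem number
and that $\rho$ has at least two atoms. Then there is
$c=c(\theta,\rho)>0$ such that
\[
|\widehat\mu(z)|\leq\exp\{-c(\log\log|z|)^2\}
\]
for all sufficiently large $|z|$.

\textup{(b)} Suppose that $\rho$ is a nondegenerate distribution on $\Z$
with finite variance and that $\widehat\rho$ has no real zero. Then the
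following are equivalent:
\begin{enumerate}
\item[\textup{(i)}] $\theta$ is neither a Pisot nor a Salem number.
\item[\textup{(ii)}] The bound \textup{(\ref{eq-main})} holds for some
$c>0$ and all large $|z|$.
\item[\textup{(iii)}] $\widehat\mu(z)=O((\log|z|)^{-A})$ as
$|z|\to\infty$, for every $A>0$.
\end{enumerate}
\end{theorem}

Part (a) puts no arithmetic condition on the atoms of $\rho$. It
therefore covers every nondegenerate homogeneous self-similar measure
with ratio $1/\theta$. The implication from (iii) to (i) is a
quantitative form of the classical construction of almost integral
multiples of powers of Salem numbers (see \cite{Sa} and \cite{PSS}).

\begin{proof}[Proof of Theorem~\ref{thm-decay}]
(a) Let $a\neq b$ be atoms of $\rho$, with masses $p$ and $q$. Since
$1-\cos2\pi x\geq8\|x\|^2$, we have
\begin{align*}
|\widehat\rho(z)|^2&=\iint\cos((x-y)z)\,\rho(dx)\rho(dy)\\
&\leq1-2pq\bigl(1-\cos((a-b)z)\bigr)
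\leq\exp\biggl\{-16pq\biggl\|\frac{(a-b)z}{2\pi}\biggr\|^2\biggr\}.
\end{align*}
For large $|z|$ write $|(a-b)z|/(2\pi)=\xi\theta^N$ with
$\xi\in[1,\theta)$ and $N$ a positive integer. Keeping the first $N+1$
factors in (\ref{eq-product}) and applying
Theorem~\ref{thm-fractional}, we get
\[
|\widehat\mu(z)|\leq\exp\biggl\{-8pq\sum_{n=0}^N\|\xi\theta^n\|^2\biggr\}
\leq\exp\biggl\{-\frac{8pq\,c(\theta)}{L(\theta)^2}(\log N)^2\biggr\}.
\]
The assertion follows, because $\log N=\log\log|z|+O(1)$.

(b) By (a), condition (i) implies (ii), and clearly (ii) implies (iii).
Suppose now that $\theta$ is a Pisot or a Salem number. We show that
(iii) fails. The function $x\mapsto|\widehat\rho(2\pi x)|$ is continuous,
positive and of period $1$, and it equals $1-O(x^2)$ near $0$. Hence
there is $C_1$ such that
\begin{equation}\label{eq-rho-lower}
|\widehat\rho(2\pi x)|\geq\exp\{-C_1\|x\|^2\},\qquad x\in\mathbb R.
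\end{equation}
Let $N\geq2$. By Minkowski's convex body theorem there is a nonzero
$\alpha\in\Z[\theta]$ with $|\alpha|\leq C_2N^{(s-1)/2}$ whose images
under the other $s-1$ embeddings of $\Q(\theta)$ have modulus at most
$N^{-1/2}$. Here $C_2$ depends only on $\theta$. The norm of $\alpha$ is
a nonzero integer, so $|\alpha|\geq1$, and we may take $\alpha\geq1$.
For $n\geq0$ the trace of $\alpha\theta^n$ is an integer, whence
$\|\alpha\theta^n\|\leq sN^{-1/2}$. For $n<0$ we use
$\|\alpha\theta^n\|\leq\min\{1,\alpha\theta^n\}$. Together these give
\[
\sum_{n=-\infty}^N\|\alpha\theta^n\|^2
\leq2s^2+\frac{\log\alpha}{\log\theta}+\frac{\theta^2}{\theta^2-1}
\leq C_3\log N.
\]
Put $z_N=2\pi\alpha\theta^N$. By (\ref{eq-product}) and
(\ref{eq-rho-lower}) we have $|\widehat\mu(z_N)|\geq N^{-C_1C_3}$, while
$\log z_N\geq N\log\theta$. Thus (iii) fails for $A>C_1C_3$.
\end{proof}

\begin{example}
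(a) Let $\theta=3/2$. There is an absolute constant $c>0$ such that, for
every real $\xi\neq0$ and all large $N$, the inequality
$\|\xi(3/2)^n\|\geq1/5$ holds for at least $c(\log N)^2$ integers
$n\in[0,N]$.

(b) For coprime integers $p>q\geq2$, the unbiased Bernoulli convolution
with $\theta=p/q$ satisfies
\[
\prod_{n=0}^\infty\bigl|\cos\bigl((q/p)^nz\bigr)\bigr|
\leq(\log|z|)^{-c\log\log|z|}
\]
for some $c=c(p,q)>0$ and all large $|z|$. In particular, Kershner's
estimate (\ref{eq-log}) is valid with every exponent $A$.

(c) A distribution on $\{0,1\}$ with two different positive masses
satisfies the assumptions of Theorem~\ref{thm-decay}(b). Hence a biased
Bernoulli convolution with algebraic $\theta$ satisfies (\ref{eq-log})
for every $A$ if and only if $\theta$ is neither Pisot nor Salem.
\end{example}

\end{document}
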